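\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{notelit}{Note on the literature}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\be{\begin{enumerate}}
\def\ee{\end{enumerate}}
\def\opp{^{\mathrm{opp}}}
\newcommand\form[1]{\langle #1\rangle}
\newcommand\ssm{\smallsetminus}
\newcommand\sub{\subseteq}
\newcommand\Z{\mathbb{Z}}
\newcommand\Gam{\Gamma}
\newcommand\Om{\Omega}
\newcommand\mS{\mathcal{S}}
\newcommand\mC{\mathcal{C}}
\newcommand\mM{\mathcal{M}}
\newcommand\supp{\operatorname{supp}}

\title{A complete criterion for surface subgroups of graph products}
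\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which graph products of groups contain the fundamental group of a
closed hyperbolic surface. Such a subgroup exists exactly when a vertex group
contains one, or the graph is not weakly chordal, or the graph has a certain
finite configuration that we call a chain. In particular, the existence of a
surface subgroup is decidable for right-angled Artin and Coxeter groups. If a
right-angled Artin group has no such subgroup, then all of its finitely generated
subgroups without $\Z^2$ are free. This answers questions of Crisp, Sageev and
Sapir, and of Kim.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gam$ be a finite simplicial graph with vertex set $V$, and let
$\{G_v : v\in V\}$ be nontrivial groups. Their \emph{graph product} $G$ is the
quotient of their free product in which $G_u$ and $G_v$ commute whenever $u$ and
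$v$ are adjacent. If every $G_v$ is $\Z$, this is the right-angled Artin group
$A(\Gam)$. If every $G_v$ has order two, it is the right-angled Coxeter group
$C(\Gam)$. As in~\cite{kim2012}, a group belongs to the class $\mS$ if it contains
the fundamental group of a closed hyperbolic surface. This paper answers the main
question of~\cite{kim2012}.

\begin{que}[Kim]\label{que:main}
When does a graph product belong to $\mS$?
\end{que}

For $A(\Gam)$ this is Problem 1.1 of Crisp, Sageev and Sapir~\cite{css2008}, and
Sapir asked for an algorithm~\cite[Section 7]{sapir2007}. Koberda recently noted
that no characterization seems to be known~\cite{koberda2026}.

Let us recall the earlier results. Write $\Gam\opp$ for the complement of $\Gam$.
The graph $\Gam$ is \emph{weakly chordal} if neither $\Gam$ nor $\Gam\opp$ has an
induced cycle of length at least five. Kim proved that $G\in\mS$ whenever $\Gam$
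is not weakly chordal~\cite[Corollaries 6 and 7]{kim2012}, extending results
of~\cite{SDS1989,kim2008,css2008}. For weakly chordal graphs, the answer was known
for $A(\Gam)$ up to eight vertices~\cite{css2008} and for $C(\Gam)$ up to
seven~\cite[Theorem 8]{kim2012}. It was also known for $A(\Gam)$ over some infinite
classes, such as chordal and chordal bipartite graphs~\cite{css2008,kim2010}.

We identify a subset $\Om\sub V$ with the subgraph it induces, and write $G_\Om$
for the subgroup generated by its vertex groups. The set $\Om$ is
\emph{irreducible} if $\Om\opp$ is nonempty and connected. The \emph{factors} of
$\Om$ are the components of $\Om\opp$, so that $G_\Om$ is the direct product of the
groups of the factors. We say $\Om$ is \emph{aperiodic} if $G_\Om$ has an element
of infinite order. Equivalently, $\Om$ contains two non-adjacent vertices or a
vertex whose group has such an element. We write $N(K)$ for the set of vertices
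outside $K$ that have a neighbor in $K$.

\begin{defn}\label{defn:chain}
Let $n\ge1$, let $\Om_1,\ldots,\Om_n\sub V$, and let $x,y$ be distinct non-adjacent
vertices outside $\Lambda=\bigcup_j\Om_j$. Put
\[
S_0=\Lambda\cap N(x),\qquad S_j=\Om_j\cap\Om_{j+1}\quad(0<j<n),\qquad
S_n=\Lambda\cap N(y).
\]
We call $(x,\Om_1,\ldots,\Om_n,y)$ a \emph{chain} if the following hold.
\be
\item The sets $\{x\}\cup S_0,\ \Om_1,\ldots,\Om_n,\ S_n\cup\{y\}$ form a path
decomposition of $\Lambda\cup\{x,y\}$. That is, each edge lies in one of them, and
the sets containing a given vertex are consecutive.
\item Each $\Om_j$ has factors $P_j\sub S_{j-1}$ and $Q_j\sub S_j$ such that
$P_j\cap S_j$ and $Q_j\cap S_{j-1}$ are aperiodic proper subsets of $P_j$ and
$Q_j$, respectively.
\ee
\end{defn}

\begin{thm}\label{thm:main}
The graph product $G$ belongs to $\mS$ if and only if some vertex group belongs to
$\mS$, or $\Gam$ is not weakly chordal, or $\Gam$ has a chain.
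\end{thm}

So only two properties of a vertex group matter: whether it belongs to $\mS$, and
whether it is a torsion group. Necessity follows from a more general statement.

\begin{thm}\label{thm:free}
Suppose $\Gam$ is weakly chordal and has no chain. Let $H\le G$ be finitely
generated, torsion-free, non-cyclic and freely indecomposable. If $H$ does not
contain $\Z^2$, then $H$ embeds into a vertex group.
\end{thm}

Let $\mathsf P_m$ denote the path on $m$ vertices. Parts (1) and (2) below settle
the two problems that close Section 5 of~\cite{kim2012}.

\begin{cor}\label{cor:coxeter}
\be
\item We have $C(\Gam)\in\mS$ if and only if $[A(\Gam),A(\Gam)]\in\mS$, if and
only if some graph product of nontrivial finite groups over $\Gam$ is in $\mS$.
\item The group $A(\mathsf P_6\opp)$ is in $\mS$, but its commutator subgroup is not.
\item The fewest vertices in a weakly chordal graph with $C(\Gam)\in\mS$ is eight.
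\ee
\end{cor}

Parts (2)--(4) of the next corollary answer problems from the introduction
of~\cite{css2008}. Part (3) was also conjectured in~\cite{kim2010}.

\begin{cor}\label{cor:artin}
\be
\item There are algorithms deciding whether $A(\Gam)\in\mS$ and whether
$C(\Gam)\in\mS$.
\item If $A(\Gam)\notin\mS$, then every finitely generated subgroup of $A(\Gam)$
without $\Z^2$ is free. In particular, every word-hyperbolic subgroup is free.
\item Suppose $\Gam=\Gam_1\cup\Gam_2$ and $\Gam_1\cap\Gam_2$ is a clique. If
$A(\Gam)\in\mS$, then $A(\Gam_1)\in\mS$ or $A(\Gam_2)\in\mS$.
\item If $a\ne b$ have the same link and $A(\Gam)\in\mS$, then
$A(\Gam\ssm\{a\})\in\mS$.
\item Infinitely many weakly chordal graphs are minimal, under induced subgraphs,
with the property $A(\Gam)\in\mS$.
\ee
\end{cor}

The paper is arranged as follows. Section~\ref{sec:prelim} collects facts on cosets
and on separators of graphs. In Section~\ref{sec:surface} we build a surface from a
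chain. Section~\ref{sec:half} shows how to extend a partial chain across a
separator. Section~\ref{sec:core} attaches combinatorial data to a subgroup without
$\Z^2$, and Section~\ref{sec:proof} uses these data to prove
Theorems~\ref{thm:free} and~\ref{thm:main}. The corollaries are deduced in
Section~\ref{sec:cor}.

\begin{notelit}
\be
\item The fact that $A(\mathsf P_6\opp)\in\mS$ is due to~\cite{css2008}. Doubling
bounded surfaces, and projecting a subgroup without $\Z^2$ to a direct factor, are
techniques from~\cite{css2008,kim2010,kim2012}. An approach through splittings over
joins was proposed in~\cite{css2008}, following an argument of Chudnovsky and Seymour.
\item Our main tool from graph theory is a theorem of Hayward~\cite{hayward1985}.
Lemmas~\ref{lem:cover} and~\ref{lem:grow} are in the spirit of the work on minimal
separators in~\cite{BBH2000,BT2001}.
\item The set $\mC$ in Section~\ref{sec:core} imitates the essential core of
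Caprace and Sageev~\cite{CS2011}. The family $\mM$ there imitates a
bramble~\cite{ST1993}. Statements like Lemma~\ref{lem:gate} are standard; see
\cite{AM2015,genevois2017}.
\item The virtual specialness theorem of~\cite{kim2012} has since been
generalized; see~\cite{HWY2026}. We do not use it.
\ee
\end{notelit}

\section{Preliminary on cosets and cuts}\label{sec:prelim}

Put $N[K]=K\cup N(K)$. Let $Y^\perp$ be the set of vertices adjacent to every
vertex of $Y$. Its elements and subsets are \emph{complete to} $Y$. A set $K$ is
\emph{$Y$--full} if $Y\sub N(K)$. Two sets are \emph{apart} if they are disjoint
and no edge joins them.

\subsection{Cosets}
We use the Cayley graph of $G$ for the generating set $\bigcup_v G_v\ssm\{1\}$. A
letter from $G_v$, and an edge given by it, has \emph{label} $v$. The normal form
theorem~\cite{green1990} says that a word is geodesic if and only if any two
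letters with the same label $v$ are separated by a letter with label outside
$N[v]$. Moreover, two geodesic words for one element differ by swaps of consecutive
letters with adjacent labels.

A subset of $G$ is \emph{convex} if it contains every geodesic between its points.
By the normal form theorem, each coset $zG_\Om$ is convex. Each $g\in G$ has a
\emph{gate} in this coset, which is the unique point of the coset lying on a
geodesic from $g$ to each of its points. If $U$ is complete to $U'$, then a convex
subset of $z(G_U\times G_{U'})$ is a product. We write $G_\Om^z=zG_\Om z^{-1}$.

\begin{lem}\label{lem:gate}
Suppose $G_Y^z\le G_\Om^{z_0}$, and let $z'$ be the gate of $z$ in $z_0G_\Om$. Then
$Y\sub\Om$ and $z^{-1}z'\in G_{Y^\perp}$. For $a\in G_Y$, the gate of $za$ is $z'a$.
\end{lem}

\begin{proof}
The element $g=z^{-1}z'$ is shortest in $gG_\Om$. Let $v\in Y$ and $1\ne s\in G_v$.
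Then $sg=gs'$ for some $1\ne s'\in G_\Om$, and $|g|+|s'|=|sg|\le|g|+1$. So $s'$ is
a letter and both words are geodesic. No geodesic word for $g$ ends with a label in
$\Om$, so $s$ must be swapped past every letter of $g$. Hence $v\in\Om$ and
$g\in G_{N(v)}$. The last claim holds because $zaz^{-1}$ preserves $z_0G_\Om$.
\end{proof}

\subsection{Cuts}
A \emph{cut} with \emph{separator} $S$ is an ordered pair $(A,B)$ of distinct
components of $\Gam\ssm S$ with $N(A)=N(B)=S$. We call $A$ and $B$ its
\emph{sides}. A vertex with neighbors in both sides lies in $S$. A connected set
$K$ is a side of some cut if and only if some connected set apart from $K$ is
$N(K)$--full. In particular, every component of $\Gam\ssm S$ is a side of some cut.

We write $(A,B)\le(A',B')$ if $A\sub A'$ and $B\supseteq B'$. Let $K$ and $K'$ be
connected and apart. Let $A$ be the component of $\Gam\ssm N[K']$ containing $K$,
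and let $B$ be the component of $\Gam\ssm N[A]$ containing $K'$. Then $(A,B)$ is
the largest cut with $K\sub A$ and $K'\sub B$, and its separator lies in $N(K')$.
We call it the cut between $K$ and $K'$ \emph{next to} $K'$. The cut next to $K$ is
defined symmetrically.

\begin{lem}\label{lem:between}
Let $(A,B)<(A',B')$ have separators $S$ and $S'$. Then $S\ssm S'$ and $S'\ssm S$
are nonempty subsets of $A'$ and $B$, respectively. If $s\in S\ssm S'$ and
$s'\in S'\ssm S$ are non-adjacent, then some cut strictly between the two has $s$
in its first side and $s'$ in its second.
\end{lem}

\begin{proof}
If $S\sub S'$, then $A$ is a component of $\Gam\ssm S'$, and the two cuts coincide.
The case $S'\sub S$ is symmetric. A vertex of $S\ssm S'$ has a neighbor in
$A\sub A'$, so it lies in $A'$; likewise $S'\ssm S\sub B$. For the last claim, take
any cut between the sets $A\cup\{s\}$ and $B'\cup\{s'\}$, which are connected and apart.
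\end{proof}

Hayward proved the following~\cite[Theorem 1]{hayward1985}. If an irreducible set
$Y$ is a minimal cutset of a weakly chordal graph, then each component of its
complement has a vertex complete to $Y$. Applied to $K\cup Y\cup K'$, this gives:

\begin{lem}[Hayward]\label{lem:hayward}
Let $\Gam$ be weakly chordal and $Y$ be irreducible. If $K$ and $K'$ are connected,
apart and $Y$--full, then $K$ has a vertex complete to $Y$.
\end{lem}

\begin{lem}\label{lem:cover}
Let $\Gam$ be weakly chordal, and let $K_1,\ldots,K_m$ be sides of cuts that are
pairwise apart. Let $Y$ be irreducible with $|Y|\ge2$. If each non-adjacent pair in
$Y$ lies in some $N(K_i)$, then some $K_i$ is $Y$--full.
\end{lem}

\begin{proof}
Suppose not. Take a minimal irreducible $Y_0\sub Y$ that lies in no $N(K_i)$; then
$|Y_0|\ge3$. Let $y$ be a vertex of $Y_0$ such that $Y_0\ssm\{y\}$ is irreducible.
Then $Y_0\ssm\{y\}\sub N(K_i)$ and $y\notin N[K_i]$ for some $i$. By
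Lemma~\ref{lem:hayward}, some $c_y\in K_i$ is complete to $Y_0\ssm\{y\}$. Different
vertices $y$ give different indices $i$, so the $c_y$ are pairwise non-adjacent.

If $Y_0\opp$ is a complete graph, then three vertices $y$ and their $c_y$ induce a
hexagon in $\Gam$. Otherwise, take a longest geodesic of $Y_0\opp$. It has length
at least two, and neither of its endpoints $y,y'$ disconnects $Y_0\opp$. Together
with $c_y$ and $c_{y'}$, it forms an induced cycle of length at least five in
$\Gam\opp$. Both cases contradict weak chordality.
\end{proof}

\section{Surfaces from chains}\label{sec:surface}

\begin{lem}\label{lem:pingpong}
Let $T,T'$ be nonempty proper subsets of an irreducible set $Y$. Then some
$h\in G_Y$ satisfies $\form{G_T,hG_{T'}h^{-1}}=G_T\ast hG_{T'}h^{-1}$.
\end{lem}

\begin{proof}
Choose a walk $v_1,\ldots,v_l$ in $Y\opp$ with $v_1\notin T$ and $v_l\notin T'$,
made of three consecutive segments each of which visits all of $Y$. Let $v_m$ end
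the first segment. Pick $1\ne h_i\in G_{v_i}$, and put $h'=h_1\cdots h_m$,
$h''=h_{m+1}\cdots h_l$ and $h=h'h''$.

For $1\ne a\in G_T$, let $i$ be the first index such that $v_i$ is not complete to
the set of labels of a geodesic word for $a$. Then $i\le m$. Also $v_i$ is not one
of these labels, because either $i=1$ or $v_{i-1}$ is complete to them. So
$h_i^{-1}ah_i$ is geodesic, and
$h'^{-1}ah'=h_m^{-1}\cdots h_i^{-1}ah_i\cdots h_m$. Similarly, for
$1\ne b\in G_{T'}$ we have
$h''bh''^{-1}=h_{m+1}\cdots h_kbh_k^{-1}\cdots h_{m+1}^{-1}$, where $v_k$ is in the
last segment and $h_kbh_k^{-1}$ is geodesic.

In an alternating product of such words, consecutive terms $a$ and $b$ are joined
by a walk $(h_i\cdots h_k)^{\pm1}$, which uses every label. Hence two successive
occurrences of a label either are separated by a neighboring letter of a walk, or
lie in one subword $h_i^{-1}ah_i$ or $h_kbh_k^{-1}$. So the product is a geodesic
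word, and is nontrivial.
\end{proof}

Let $\Sigma$ be a torus with eight holes. We write
\[
\pi=\pi_1(\Sigma)=\form{\alpha,\beta,l_1,\ldots,l_4,r_1,\ldots,r_4\mid
[\alpha,\beta]\,l_1\cdots l_4\,r_1\cdots r_4},
\]
and put $(\epsilon_1,\ldots,\epsilon_4)=(1,1,-1,-1)$.

\begin{lem}\label{lem:torus}
Let $F$ be free on $u,g$, and put $w=u^2g^2u^{-2}g^{-2}$. There is an embedding
$\pi\to F$ sending $l_i$ and $r_i$ to conjugates of $u^{2\epsilon_i}$ and
$w^{2\epsilon_i}$, respectively. There is another sending them to conjugates of
$w^{2\epsilon_i}$ and $g^{2\epsilon_i}$.
\end{lem}

\begin{proof}
Put $u_i=g^iug^{-i}$ and
$(e_0,\ldots,e_4)=(u_4^2,\ u_2^2,\ u_0^2,\ u_0u_2^2u_0^{-1},\ u_0u_4^2u_0^{-1})$.
These are powers of the members of a basis of an index two subgroup of
$\form{u_0,u_2,u_4}$, so they are a basis of the group they generate. This is the
group of a sphere with six holes whose boundary elements are
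\[
e_0^{-1},\quad e_0e_1^{-1},\quad e_1e_2^{-1},\quad e_2e_3^{-1},\quad
e_3e_4^{-1},\quad e_4 .
\]
In $F$ they are conjugate to $u^{-2},w^{-1},w^{-1},w,w,u^2$. Take the double cover
in which $e_1,e_3$ are odd and $e_0,e_2,e_4$ are even. It has Euler characteristic
$-8$ and eight boundary components, of the required types. So it is a copy of
$\Sigma$. For the second embedding, exchange $u$ and $g$, which inverts $w$, and
permute the boundary components by a homeomorphism.
\end{proof}

\begin{prop}\label{prop:surface}
If $\Gam$ has a chain, then $G\in\mS$.
\end{prop}

\begin{proof}
We use the notation of Definition~\ref{defn:chain}. For $0\le j\le n$ and each
aperiodic factor $Y$ of $S_j$, we choose an element $z_j(Y)\in G_Y$ of infinite
order. We let $z_j\in G_{S_j}$ be the product of these elements.

The choice is made by induction on $|Y|$. It is arbitrary unless $Y=Q_j$ or
$Y=P_{j+1}$. If $Y=Q_j$, let $T=Y\cap S_{j-1}$ and let $u$ be the $G_Y$--coordinate
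of $z_{j-1}$. If $Y=P_{j+1}$, let $T'=Y\cap S_{j+1}$ and let $u'$ be the
$G_Y$--coordinate of $z_{j+1}$. If only one case applies, set $(T,u)=(T',u')$.
Since $T$ and $T'$ are aperiodic proper subsets of $Y$, the elements $u\in G_T$ and
$u'\in G_{T'}$ are already defined and have infinite order. Take $h$ from
Lemma~\ref{lem:pingpong} and put $g=hu'h^{-1}$. Then $F=\form{u,g}$ is free of rank
two, and
\begin{equation}\label{eq:cyclic}
F\cap G_T=\form{u},\qquad F\cap hG_{T'}h^{-1}=\form{g}.
\end{equation}
We set $z_j(Y)=u^2g^2u^{-2}g^{-2}$.

Next we define $\phi_j\colon\pi\to G_{\Om_j}$ one coordinate at a time. For $Q_j$,
use the first embedding of Lemma~\ref{lem:torus} into the group $F$ chosen with
$z_j(Q_j)$. For $P_j$, use the second embedding into the group $F$ chosen with
$z_{j-1}(P_j)$. For any other factor, kill $\alpha$ and $\beta$, and send $l_i$ and
$r_i$ to the coordinates of $z_{j-1}^{2\epsilon_i}$ and $z_j^{2\epsilon_i}$. Then
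$\phi_j$ is injective, and
\[
\phi_j(l_i)=f_i\,z_{j-1}^{2\epsilon_i}f_i^{-1},\qquad
\phi_j(r_i)=f_i'\,z_j^{2\epsilon_i}f_i'^{-1}.
\]
Here the $Q_j$--coordinate of $f_i$ lies in the relevant $F$, and the
$P_j$--coordinate of $f_i'$ lies in the relevant $Fh$. By~\eqref{eq:cyclic}, the
cosets $f_iG_{S_{j-1}}$ and $f_i'G_{S_j}$ have cyclic stabilizers in $\pi$. Assign
these cosets to the boundary lines of $\widetilde\Sigma$ stabilized by $l_i$ and
$r_i$, and extend equivariantly. Distinct boundary lines have non-commuting
stabilizers. So distinct lines over the $l_i$ receive distinct cosets, and so do
distinct lines over the $r_i$.

The group $G_{\Lambda\cup\{x,y\}}$ splits as a segment of groups, with vertex groups
\[
G_x\times G_{S_0},\quad G_{\Om_1},\ \ldots,\ G_{\Om_n},\quad G_{S_n}\times G_y
\]
and edge groups $G_{S_j}$. Take copies $\Sigma_j^+,\Sigma_j^-$ of $\Sigma$ for
$1\le j\le n$, mapped to the corresponding graph of spaces by $\phi_j$. Join $r_i$
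in $\Sigma_j^\pm$ to $l_i$ in $\Sigma_{j+1}^\pm$ through the edge space, using the
conjugators above. Join the two copies of $l_i$ in $\Sigma_1^\pm$ by an annulus
whose core reads $z_0^{2\epsilon_i}$ and whose crossing arc reads a nontrivial
element of $G_x$. Join the copies of $r_i$ in $\Sigma_n^\pm$ in the same way, using
$G_y$.

We obtain a closed connected surface of Euler characteristic $-16n$. The induced
map of Bass--Serre trees is locally injective: we checked this for the
$\Sigma_j^\pm$, and it is clear for the end annuli. So the map of trees is
injective, and the kernel of the induced homomorphism lies in a vertex group of the
surface. The homomorphism is injective on vertex groups, so the kernel is trivial.
\end{proof}

\section{Half-chains}\label{sec:half}

From here to the end of Section~\ref{sec:proof}, we assume that $\Gam$ is weakly
chordal and has no chain.

\begin{defn}
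Let $(A,B)$ be a cut with separator $S$. A \emph{half-chain} of $B$ is a sequence
$(\Om_1,\ldots,\Om_n,y)$ in $S\cup B$, with $S\sub\Om_1$, that becomes a chain when
$A$ is contracted to a vertex $x$ placed in front.

Let $Z\sub S$ be a set whose factors are aperiodic, and let $S(Z)$ be the union of
the factors of $S$ that meet $Z$. We say $B$ is \emph{closed for $Z$} if it has a
half-chain or a vertex complete to $S(Z)$. The same terms apply to $A$.
\end{defn}

Let $(A,B)\le(A',B')$ have separators $S$ and $S'$. A \emph{switch} between these
cuts is a pair of irreducible sets $P\sub S$ and $Q\sub S'$, complete to each other,
with $P\not\sub S'$ and $Q\not\sub S$. Two remarks follow directly from the
definitions.

\be
\item[(H1)] Let $(P,Q)$ be a switch consisting of factors of $S\cup S'$, with
$P\cap S'$ and $Q\cap S$ aperiodic. Suppose $B'$ has a half-chain, or a vertex
complete to $Q$ and to an aperiodic subset of $P$. Then $B$ has a half-chain with
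$\Om_1=S\cup S'$ and $(P_1,Q_1)=(P,Q)$.
\item[(H2)] If $B$ has a half-chain, then $A$ has neither a half-chain nor a vertex
complete to $P_1$ and to an aperiodic subset of $Q_1$. Either one would complete a
chain.
\ee

\begin{lem}\label{lem:transfer}
Let $(A,B)\le(A',B')$ have separators $S$ and $S'$, and let $Z\sub S\cap S'$ have
aperiodic factors. If $B'$ is closed for $Z$, then so is $B$.
\end{lem}

\begin{proof}
The set $Z$ lies in the separator of every intermediate cut. So we may assume that
the two cuts are distinct and that no cut lies strictly between them. By
Lemma~\ref{lem:between}, $S\ssm S'$ is complete to $S'\ssm S$. By
Lemma~\ref{lem:cover} applied to $A$ and $B'$, each factor of $S\cup S'$ lies in
$S$ or in $S'$.

Choose factors $P\not\sub S'$ and $Q\not\sub S$ of $S\cup S'$, with $P$ meeting $Z$
if possible. If $Q$ misses $Z$, then a vertex of $Q\ssm S\sub B$ is complete to
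$S(Z)$, and we are done. So assume $Q$ meets $Z$. Then $Q\cap S$ is aperiodic.

Suppose $B'$ has a half-chain. If $P\cap S'$ is aperiodic, then (H1) applies.
Otherwise a vertex of $P\ssm S'\sub A'$ is complete to every aperiodic factor of
$S'$, which contradicts (H2).

Suppose instead that $y\in B'$ is complete to $S'(Z)$. If $P$ meets $Z$, then (H1)
applies. Otherwise $S(Z)\sub S'(Z)$ by the choice of $P$, so $y$ is complete to
$S(Z)$.
\end{proof}

\begin{lem}\label{lem:squeeze}
Let $(P_0,Q_0)$ be a switch between cuts $c_1\le c_2$. Then there are cuts
$c_1\le c\le c'\le c_2$, with separators $T$ and $T'$, and a switch $(P,Q)$ between
$c$ and $c'$, such that $P\supseteq P_0$ and $Q\supseteq Q_0$ are factors of
$T\cup T'$.
\end{lem}

\begin{proof}
Consider all $c=(A,B)$, $c'=(A',B')$ and $(P,Q)$ as stated, without requiring $P$
and $Q$ to be factors. Minimize $|A'\ssm A|$, and then maximize $|P\cup Q|$.

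Suppose $p\in P\ssm T'$ is not adjacent to some $s'\in T'\ssm T$.
Lemma~\ref{lem:between} gives a cut strictly between $c$ and $c'$ with $p$ in its
first side. Its separator contains $Q$, because every vertex of $Q$ is adjacent to
$p$ and to $B'$. This cut could replace $c'$, which is a contradiction. So
$P\ssm T'$ is complete to $T'\ssm T$. Symmetrically, $Q\ssm T$ is complete to
$T\ssm T'$.

Suppose $v\in(T\cup T')\ssm(P\cup Q)$ is not complete to $P$. If $v\notin T$, then
each non-adjacent pair of the irreducible set $P\cup\{v\}$ lies in $T$ or in $T'$,
while the whole set lies in neither. This contradicts Lemma~\ref{lem:cover} for $A$
and $B'$. So $v\in T$. By maximality, $v$ is not complete to $Q$, and so $v\in T'$
by symmetry. Now $P\cup Q\cup\{v\}$ contradicts Lemma~\ref{lem:cover} in the same
way. Hence $P$ is a factor of $T\cup T'$, and similarly so is $Q$.
\end{proof}

\section{Cores of subgroups without $\Z^2$}\label{sec:core}

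In this section and the next, $H$ is as in Theorem~\ref{thm:free}. We assume, for a
contradiction, that $H$ does not embed into a vertex group.

\subsection{A convex set}
We say $\Om$ is \emph{occupied at $z$} if $H\cap G_\Om^z\ne1$. Given a convex set
$\mC\sub G$, a component $K$ of $\Gam\ssm\Om$ is \emph{live} at $(z,\Om)$ if some
edge of $\mC$ with label in $K$ has an endpoint in $zG_\Om$.

\begin{lem}\label{lem:convex}
There is a nonempty $H$--invariant convex set $\mC\sub G$ such that $\Om$ is
occupied at $z$ whenever two components of $\Gam\ssm\Om$ are live at $(z,\Om)$.
\end{lem}

\begin{proof}
There are finitely many splittings $G=G_{\Om\cup K}\ast_{G_\Om}G_{V\ssm K}$, where
$K$ is a component of a disconnected graph $\Gam\ssm\Om$. We start with $\mC=G$ and
treat these splittings in turn. Regard the vertices and edges of the Bass--Serre
tree as cosets. The vertices that meet $\mC$ span an $H$--invariant subtree. Since
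$H$ is finitely generated, this contains a minimal invariant subtree $T_0$. The
union of the vertex cosets of $T_0$ is convex, since a path that leaves it through
an edge coset must return through the same coset. We replace $\mC$ by its
intersection with this union.

Suppose $K$ and another component are live at $(z,\Om)$ for the final set $\mC$.
Then the corresponding $T_0$ has vertices on both sides of the edge $zG_\Om$, and
so contains it. As $H$ is non-cyclic and freely indecomposable, this edge has a
nontrivial stabilizer in $H$.
\end{proof}

We fix such a set $\mC$. From now on, all base points $z$ lie in $\mC$. Let
$\supp(z,\Om)$ be the set of labels of the edges of $\mC\cap zG_\Om$. We say $Y$ is
\emph{tight at $z$} if $\supp(z,Y)=Y$. Convexity gives two properties.
\be
\item[(S1)] We have $\mC\cap zG_\Om\sub zG_{\supp(z,\Om)}$, and hence
$H\cap G_\Om^z\le G^z_{\supp(z,\Om)}$.
\item[(S2)] If $U$ is complete to $U'$, then
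$\supp(z,U\cup U')=\supp(z,U)\cup\supp(z,U')$. In particular, every union of
factors of $\supp(z,\Om)$ is tight at $z$.
\ee

\subsection{Heavy and light sets}
A \emph{candidate} is a subgroup $M=G_Y^z$, where $Y$ is irreducible and tight at
$z$, and $Y^\perp$ is not occupied at $z$. Put $M^\perp=G_{Y^\perp}^z$. By
Lemma~\ref{lem:gate}, $M^\perp$ depends only on $M$. The same lemma shows that the
relation $M\le M'^\perp$ is symmetric, and that it never holds between conjugates.
By Zorn's lemma, we may fix a maximal $H$--invariant family $\mM$ of candidates in
which no two members are so related.

We say $\Om$ is \emph{heavy at $z$} if $G_\Om^z$ contains a member of $\mM$, and
\emph{light} otherwise. The gate of a point of $\mC$ in $zG_\Om$ lies in $\mC$. So
Lemma~\ref{lem:gate} shows that a member of $\mM$ inside $G_\Om^z$ has the form
$G_Y^{z'}$, with $z'\in\mC\cap zG_\Om$ and $Y\sub\supp(z,\Om)$. Hence the following
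hold at $z$.
\be
\item[(M1)] If $\Om$ is heavy, then $\supp(z,\Om)$ is heavy, and $\Om^\perp$ is
light and unoccupied. A heavy set has exactly one heavy factor.
\item[(M2)] If $Y$ is irreducible, tight and light, then $Y^\perp$ is occupied or
heavy. This is the maximality of $\mM$.
\item[(M3)] A single vertex is light.
\ee
To see (M3), suppose $\{v\}$ is tight and $N(v)$ is unoccupied at $z$. By (S2), the
same holds at each $z'\in\mC\cap zG_{N[v]}$. Then $\{v\}$ is live at $(z',N(v))$,
so no other component is. Therefore $\mC\sub zG_{N[v]}$ and
$H\le G^z_v\times G^z_{N(v)}$. So $H$ embeds into $G_v$, contrary to our assumption.

\subsection{Rooms and cores}
A \emph{room} is a pair $(z,\Om)$ such that $\Om$ is light and occupied at $z$.
Suppose two unions $U,U'$ of factors of $\supp(z,\Om)$ are occupied, by elements
$h$ and $h'$. Then $[h,h']\in G_{U\cap U'}^z$. If this commutator is trivial, then
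$h$ and $h'$ have a common nontrivial power, since $H$ is torsion-free and has no
$\Z^2$. In both cases $U\cap U'$ is occupied.

So there is a least occupied union $W$ of factors of $\supp(z,\Om)$, which we call
the \emph{core} of the room. It does not change when $z$ moves within
$\mC\cap zG_\Om$. Note that $\supp(z,\Om)\sub W\cup W^\perp$, and that $(z,W)$ is a
room with core $W$. We say a core $W'$ is \emph{above} $W$ if each factor of $W'$
contains a factor of $W$. If also $W'\ne W$, then $W'$ has fewer factors than $W$,
or has as many and properly contains $W$. So this is a partial order.

\begin{lem}\label{lem:core}
Let $(z,\Om)$ be a room with core $W$.
\be
\item The factors of $W$ are aperiodic. If $(z,\Om')$ is a room with $\Om'\sub\Om$,
then $W$ is above its core.
\item Let $W'$ be the core of a room at $z$. If $W'$ is above $W$ and $W'\sub\Om$,
then $W'=W$.
\item For each factor $Y$ of $W$, some live component of $\Gam\ssm\Om$ is $Y$--full.
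\item Let $D$ be connected, disjoint from $W$ and not $W$--full, with
$N(D)\sub\Om$. If an edge of $\mC$ at $z$ has its label in $D$, then $(z,N(D))$ is
a room.
\ee
\end{lem}

\begin{proof}
For a factor $Y$ of $W$, the set $\supp(z,\Om)\ssm Y$ is unoccupied. So every
nontrivial element of $H\cap G_\Om^z$ has a $Y$--coordinate of infinite order. This
gives (1).

In (2), $W'$ is tight, so it lies in $\supp(z,\Om)$. Each factor of $W'$ is
irreducible and contains a factor of this support, so it equals that factor. Thus
$W'$ is an occupied union of factors of $W$, and $W'=W$.

If (3) fails, then no live component meets $Y^\perp$. So
$\supp(z,Y^\perp)\sub\supp(z,\Om)\ssm Y$. The latter set is light and unoccupied.
By (S1) and (M1), so is $Y^\perp$. This contradicts (M2).

In (4), $W$ is tight and $W\not\sub N(D)$. So a path from $z$ in $\mC\cap zG_W$
leaves $zG_{N(D)}$ by an edge with label in $W\ssm N(D)$. Hence $D$ and another
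component are live at $(z,N(D))$, and Lemma~\ref{lem:convex} applies.
\end{proof}

A set $\Om$ is \emph{tame} if each component of $\Gam\ssm\Om$ is a side of a cut.

\begin{lem}\label{lem:grow}
Fix $z$. Let $(A,D)$ be a cut whose separator $S$ is light. Let $X\sub V\ssm S$
satisfy $D\not\sub X$. Suppose each component $K$ of $X$ is a side of a cut and has
$N(K)$ light. Then there is a tame light set $\Om$ with
$S\subsetneq\Om\sub(S\cup D)\ssm X$.
\end{lem}

\begin{proof}
The set $(S\cup D)\ssm X$ has all the required properties except perhaps
lightness. Suppose $\Om$ has these other properties and has a heavy factor $Y$. It
suffices to produce another such set that is light or has a smaller heavy factor.

Let $K$ be a $Y$--full component of $\Gam\ssm\Om$, with opposite side $K^*$. Then
$K\sub D$, since $S$ is light. Add $K\cap Y^\perp$ to $\Om$. These vertices avoid
$X$, since no component of $X$ is $Y$--full. By Lemma~\ref{lem:hayward}, each
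component $K'$ of $K\ssm Y^\perp$ is apart from some $y\in Y$. The connected set
$K^*\cup\{y\}$ is apart from $K'$ and is $N(K')$--full. So $\Om$ is still tame, and
$Y$ is still its heavy factor. We may therefore assume that no component of
$\Gam\ssm\Om$ is $Y$--full.

By (M3) and Lemma~\ref{lem:cover}, there are non-adjacent $a,b\in Y$ such that no
component is adjacent to both. Let $K_a$ be the union of $\{a\}$ and the components
adjacent to $a$. The cut between $K_a$ and $\{b\}$ next to $K_a$ has its separator
in $\Om$. One of its sides, say $L$, misses $A$, and therefore misses $S$. As $L$
contains $a$ or $b$, we have $L\sub D$.

The set $\Om\ssm L$ is tame and contains $S$. If it were equal to $S$, then $L=D$
and $N(L)=S$. But $\Om\ssm L$ contains one of $a,b$, and neither lies in $N(L)$. So
$\Om\ssm L\ne S$. Finally, a heavy factor of $\Om\ssm L$ lies in
$Y\ssm L\subsetneq Y$.
\end{proof}

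\begin{lem}\label{lem:start}
There is a room $(z,\Om)$ with $\Om$ tame.
\end{lem}

\begin{proof}
Start from $\Om=V$ and run the preceding proof, taking $L$ to be either side. This
gives a tame light set at any $z$. Suppose no tame light set is occupied. For each
such pair $(z,\Om)$ we have $\mC\not\sub zG_\Om$, so exactly one component $D$ is
live. Choose the pair with $|D|$ least, and with $z$ on an edge of $\mC$ labeled in $D$.

Lemma~\ref{lem:grow}, with $X=\varnothing$, gives a tame light set $\Om'$ with
$N(D)\subsetneq\Om'\sub N[D]$. By minimality, its live component $D'$ is not inside
$D$, so it is a component of $\Gam\ssm N(D)$. Let $z'\in zG_{\Om'}$ lie on an edge
of $\mC$ labeled in $D'$. Follow a geodesic from $z'$ to $z$, and then the chosen
edge at $z$. This path leaves $z'G_{N(D)}$ by an edge labeled in $D$. So $N(D)$ is
occupied at $z'$, and $\Om'$ is occupied at $z$. This is a contradiction.
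\end{proof}

\section{Graphs without chains}\label{sec:proof}

Consider the following statement.
\be
\item[$(*)$] If $(A,B)$ is a cut with separator $S$, if $(z,S)$ is a room with core
$Z$, and if $B$ is live at $(z,S)$, then $B$ is closed for $Z$.
\ee
If $(*)$ fails, we fix a counterexample $(A,B),S,z_0,Z$ with $|B|$ least. If $(*)$
holds, we put $B=V$ and $S=\varnothing$, and disregard every condition below that
mentions $A$ or $Z$. In both cases, $(*)$ is available for cuts whose second side
is a proper subset of $B$. We will reach a contradiction in both cases at once.

\subsection{Bases, sites and anchors}
For $\Om\sub S\cup B$, a component of $\Gam\ssm\Om$ is \emph{outer} if it is not
inside $B$. An outer component either contains $A$ or is a component of
$\Gam\ssm S$. The one containing $A$ is $(S\cap\Om)$--full. So it is $Y$--full
whenever some outer component is.

A \emph{base} is a room $(z,\Om)$ with $\Om\sub S\cup B$, whose core $W$ is above
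$Z$ and whose outer components are sides of cuts. It is a \emph{site} if $\Om$ is
tame and no outer component is $W$--full. The core of a site is not contained in $S$.

Let $W$ be the core of a base. An \emph{anchor} for $W$ is a connected set of one
of the following three types. Each anchor has a \emph{trace}.
\be
\item[(A1)] The set $A$. Its trace is the union of the factors of $Z$ that lie in $W$.
\item[(A2)] A singleton $\{t\}$ with $t\in W^\perp$. Its trace is $W$.
\item[(A3)] A connected set $D\sub B\ssm W$ that is not $W$--full and is live at
some room $(z,N(D))$, whose core $W_D$ lies in $W\cup W^\perp$ and meets every
factor of $W$. Its trace is $W_D\cap W$.
\ee
The trace of an anchor $E$ lies in $W\cap N(E)$, meets every factor of $W$, and has
aperiodic factors.

\begin{lem}\label{lem:above}
Let $(z,\Om)$ be a base with core $W$, and let $X$ be the union of its outer
components. Let $\Om'\supseteq W$ be tame, light at $z$ and disjoint from $X$. Then
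the room $(z,\Om')$ has core $W$, or some site has its core strictly above $W$.
\end{lem}

\begin{proof}
The core $W'$ of $(z,\Om')$ is above $W$. Suppose $W'\ne W$. Then $W'\not\sub\Om$
by Lemma~\ref{lem:core}~(2). If $(z,\Om')$ is not a site, then the component $D$ of
$\Gam\ssm\Om'$ containing $A$ is $W'$--full. It is not inside $X$, since
$N(X)\sub\Om$. Replace $\Om'$ by the set that Lemma~\ref{lem:grow} gives for $D$
and $X$. The new core is above $W'$, and the component containing $A$ has shrunk.
Repeating this, we reach a site.
\end{proof}

\begin{lem}\label{lem:probe}
Let $(z,\Om)$ be a base with core $W$, and let $K\sub B$ be a live component of
$\Gam\ssm\Om$. If $K$ is $W$--full, assume that it lies in a side $D_0$ of a cut
with $N(D_0)\sub\Om$ and $D_0\cap\Om\sub W^\perp$. Then $K$ contains an anchor for
$W$, or some site has its core strictly above $W$.
\end{lem}

The extra assumption holds with $D_0=K$ when $K$ is itself a side of a cut.

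\begin{proof}
Assume there is no such site. Move $z$ so that an edge of $\mC$ at $z$ has a label
$v\in K$. We may assume $v\notin W^\perp$. If $K$ is not $W$--full, then it is an
anchor by Lemma~\ref{lem:core}~(1) and (4).

Otherwise, start with $D=D_0$. While $D$ is $W$--full, apply Lemma~\ref{lem:grow}
to $D$ and the union $X$ of the outer components, obtaining $\Om'$. By
Lemma~\ref{lem:above}, the room $(z,\Om')$ has core $W$. Its support lies in
$W\cup W^\perp$, so $v\notin\Om'$. Replace $D$ by the component of $\Gam\ssm\Om'$
containing $v$, which is smaller.

At the end, $D$ is not $W$--full, so it misses $W^\perp$. Hence it misses $\Om$,
and $D\sub K$. Lemma~\ref{lem:core}~(1) and (4), applied to the last room, show
that $D$ is an anchor.
\end{proof}

\begin{lem}\label{lem:anchor}
Let $W$ be the core of a base. Let $(A',B')$ be a cut with $W\sub N[A']$ and
$A\not\sub B'$. If $B'$ contains an anchor $E$ for $W$, then $B'$ is closed for the
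trace of $E$.
\end{lem}

\begin{proof}
Let $(A'',B'')$ be the cut between $A'$ and $E$ next to $E$. Then
$(A',B')\le(A'',B'')$, and the trace lies in both separators. By
Lemma~\ref{lem:transfer}, it suffices to show that $B''$ is closed for the trace.
This is clear if $E=\{t\}$, since $t$ is complete to $N(A'')$.

Let $E=D$ be of type (A3), and choose its point $z$ on an edge of $\mC$ labeled in
$D$. A vertex $w\in W\ssm N(D)$ lies in $N[A']\ssm N[D]$, and hence in $A''$. So
$W\cup W^\perp\sub N[A'']$, which gives $W_D\sub N(A'')\sub N(D)$. By
Lemma~\ref{lem:core}~(1) and (2), $(z,N(A''))$ is a room with core $W_D$. The side
$B''$ is live at this room.

If $B''$ met $S$, it would contain $A$, since $A$ avoids $N(D)$. But $B''\sub B'$,
so $B''\sub B$. Also $B''\ne B$, because the opposite side contains
$w\in S\cup B$. So $(*)$ shows that $B''$ is closed for $W_D$, and hence for the
trace.
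\end{proof}

We can now see that a site exists. If $(*)$ holds, this is Lemma~\ref{lem:start}.
If it fails, apply Lemma~\ref{lem:probe} to the base $(z_0,S)$ and $K=B$. An anchor
for $Z$ in $B$ would make $B$ closed for $Z$, by Lemma~\ref{lem:anchor}. So a site
exists in this case too.

\subsection{A maximal site}
Fix $W$ maximal among the cores of sites. From now on, anchors are anchors for $W$.
For a base with core $W$, the second alternative in Lemmas~\ref{lem:above}
and~\ref{lem:probe} cannot occur. Since $W$ meets $B$, we have $W^\perp\sub S\cup B$.

\begin{lem}\label{lem:noswitch}
Let $K,K'$ be connected and apart, each containing an anchor. Then there are no
irreducible sets $P_0,Q_0$, complete to each other, with both of these properties.
\be
\item $K$ is $P_0$--full but not $Q_0$--full, and $K'$ is $Q_0$--full but not
$P_0$--full.
\item Both $P_0$ and $Q_0$ meet $W$, and each factor of $W$ lies in one of them or
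is complete to both.
\ee
\end{lem}

\begin{proof}
Suppose such sets exist. Let $(A_1,B_1)\le(A_2,B_2)$ be the cuts between $K$ and
$K'$ next to $K$ and next to $K'$. Then $P_0\ssm N(K')\sub A_2$ and
$Q_0\ssm N(K)\sub B_1$. It follows that $(P_0,Q_0)$ is a switch between these cuts,
and that $W\sub N[A_2]\cap N[B_1]$. Take $c=(A_c,B_c)$, $c'=(A_{c'},B_{c'})$, $T$,
$T'$, $P$ and $Q$ from Lemma~\ref{lem:squeeze}.

Let $Z_1$ and $Z_2$ be the traces of anchors in $K$ and $K'$, intersected with
$P_0\cup Q_0$. Each of them has aperiodic factors and meets both $P_0$ and $Q_0$.
We have $Z_1\sub T$ and $Z_2\sub T'$, since their vertices have neighbors in both
sides of the respective cuts.

By symmetry, assume $A\not\sub B_2$. By Lemmas~\ref{lem:anchor}
and~\ref{lem:transfer}, $B_{c'}$ is closed for $Z_2$. By (H1), $B_c$ has a
half-chain that begins with the factors $P,Q$. So (H2) gives:
\be
\item[$(\dagger)$] $A_c$ is not closed for any set that lies in $T$, has aperiodic
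factors, and meets both $P$ and $Q$.
\ee
If $A\not\sub A_1$, or if $(*)$ holds, the same two lemmas show that $A_c$ is
closed for $Z_1$. This contradicts $(\dagger)$.

So $(*)$ fails and $A\sub A_1$. The side $B_1$ avoids $A\cup S$ and contains an
anchor, so $B_1\sub B$. Thus $(A,B)\le c$. Choose factors $F\sub P_0$ and
$F'\sub Q_0$ of $Z$. They lie in $T$, since their vertices have neighbors in both
sides of $c$. Any other vertex $t\in Z$ is complete to $F\cup F'$ and lies in
$A_c\cup T$. If $t\in A_c$, apply Lemma~\ref{lem:transfer} to $c$ and the cut
between $\{t\}$ and $B_c$ next to $\{t\}$. It shows that $A_c$ is closed for
$F\cup F'$, against $(\dagger)$.

Hence $Z\sub T$. Since $B_c$ has a half-chain, Lemma~\ref{lem:transfer} shows that
$B$ is closed for $Z$. This contradicts the choice of $B$.
\end{proof}

\begin{lem}\label{lem:mirror}
Let $U\supseteq W$ be a set each of whose factors meets $W$. Let $K,K'$ be
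connected, apart and $U$--full, each containing an anchor. Then $K$ meets $U^\perp$.
\end{lem}

\begin{proof}
We may shrink $K$ so that it is minimal among connected $U$--full sets containing a
given anchor $E$. If $K=E$, then $E$ has type (A2), since the other types are not
$W$--full. In that case we are done.

Otherwise, choose $u\in K\ssm E$ such that $K_0=K\ssm\{u\}$ is connected. By
minimality, $K_0$ is not $Q_0$--full for some factor $Q_0$ of $U$. By
Lemma~\ref{lem:hayward}, $u$ is complete to every factor on which $K_0$ is not
full. So the factor $P_0$ of $U\cup\{u\}$ containing $u$ lies in $N(K_0)$ and is
complete to $Q_0$. If $u\notin U^\perp$, then $P_0$ meets $W$. The sets $K_0$,
$K'$, $P_0$ and $Q_0$ then contradict Lemma~\ref{lem:noswitch}.
\end{proof}

\begin{lem}\label{lem:full}
Every base with core $W$ has a $W$--full component that is live or outer.
\end{lem}

\begin{proof}
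Suppose not. Consider the live components inside $B$, together with the component
containing $A$. Each contains an anchor, by Lemma~\ref{lem:probe}, and none is
$W$--full. By Lemma~\ref{lem:core}~(3), for each factor of $W$ one of them is full.

Choose one, $K$, that is full for a maximal set of factors. Let $Q_0$ be a factor
for which $K$ is not full, and let $K'$ be one of them that is $Q_0$--full. By
maximality, there is a factor $P_0$ for which $K$ is full and $K'$ is not. This
contradicts Lemma~\ref{lem:noswitch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
By Lemma~\ref{lem:full}, each site with core $W$ has a live $W$--full component.
Choose such a site $(z,\Om_0)$ and component $D$ with $|D|$ least. By
Lemma~\ref{lem:probe}, $D$ contains an anchor. Apply Lemma~\ref{lem:grow} to $D$
with $X=\varnothing$. By Lemma~\ref{lem:above}, the resulting tame room $(z,\Om')$
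has core $W$.

If this room is not a site, let $D'$ be its component containing $A$. If it is a
site, let $D'$ be a live $W$--full component; this is not inside $D$, by
minimality. In both cases $D'$ is $W$--full, is apart from $D$, and contains an
anchor.

So there is a cut with an anchor in each side, whose separator $T$ satisfies
$W\sub T$ and $T(W)\sub\Om_0$. For instance, take the cut between $D$ and $D'$ next
to $D$. Choose such a cut with $U=T(W)$ minimal. By Lemma~\ref{lem:mirror}, each
side meets $U^\perp$. Put $\Om=U\cup U^\perp$, so that $T\sub\Om\sub S\cup B$.
Every component $K$ of $\Gam\ssm\Om$ lies in a component of $\Gam\ssm T$. Hence it
is apart from some $t\in U^\perp$, and $\{t\}$ is an anchor.

We claim that if $K$ contains an anchor, then $K$ is not $W$--full. Suppose it is.
By Lemma~\ref{lem:mirror}, $K$ is not $U$--full. Let $T'\sub N(K)$ be the separator
of the cut between $K$ and $\{t\}$ next to $K$. Then $W\sub T'$ and
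$T'(W)\sub U\cap N(K)\subsetneq U$. This contradicts the choice of $U$ and proves
the claim.

In particular, no outer component $K$ is $W$--full. For $w\in W\ssm N(K)$, the edge
$\{w,t\}$ is apart from $K$ and is $N(K)$--full. So outer components are sides of
cuts. At $z$, the set $U\sub\Om_0$ is light and occupied. So $U^\perp$ and $\Om$
are light, by (M1). By (S2), we have $W\sub\supp(z,\Om)\sub W\cup W^\perp$. Hence
$(z,\Om)$ is a base with core $W$.

By Lemma~\ref{lem:full}, some live component $K\sub B$ is $W$--full. Apply
Lemma~\ref{lem:probe}, taking for $D_0$ the component of $\Gam\ssm T$ that contains
$K$. It shows that $K$ contains an anchor. This contradicts the claim and completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A graph product of nontrivial groups over a cycle of length at least five, or over
its complement, is in $\mS$~\cite[Corollaries 6 and 7]{kim2012}. Together with
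Proposition~\ref{prop:surface}, this shows that each of the three conditions is
sufficient. Conversely, the group of a closed hyperbolic surface satisfies the
hypotheses on $H$ in Theorem~\ref{thm:free}.
\end{proof}

\section{Right-angled Artin and Coxeter groups}\label{sec:cor}

For $A(\Gam)$, a set is aperiodic if and only if it is nonempty. For a graph
product of finite groups, a set is aperiodic if and only if it is not a clique.

\begin{exmp}\label{exmp:path}
Number the vertices of $\mathsf P_{2m}$ in order, and consider the weakly chordal
graph $\mathsf P_{2m}\opp$. Put $x=m$, $y=m+1$, $Q_1=\{1,\ldots,m-1\}$,
$P_1=\{m+2,\ldots,2m\}$ and $\Om_1=P_1\cup Q_1$. Then $(x,\Om_1,y)$ is a chain for
the Artin group if $m\ge3$, and for the Coxeter group if $m\ge4$.
\end{exmp}

\begin{proof}[Proof of Corollary~\ref{cor:coxeter}]
The criterion of Theorem~\ref{thm:main} is the same for all choices of nontrivial
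finite vertex groups. By~\cite[Theorem 4~(3)]{kim2012}, $[A(\Gam),A(\Gam)]\in\mS$
if and only if some graph product of finite groups over $\Gam$ is in $\mS$. This
gives (1). In a chain for $C(\Gam)$, both $P_1$ and $Q_1$ have at least three
vertices, so the chain has at least eight. Now (2) and (3) follow from
Example~\ref{exmp:path}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:artin}]
(1) In a chain, a vertex of $P_j\ssm S_j$ lies in no later set. So $n\le|V|$, and
the criterion can be checked by a finite search.

(2) Apply Theorem~\ref{thm:free} to the factors of a Grushko decomposition.

(3) A cycle of length at least five, or its complement, is not disconnected by
removing a clique, so it lies in one $\Gam_i$. In a chain, $P_j$ and $Q_j$ are not
cliques, so the same is true of each $\Om_j$. Consecutive sets $\Om_j$ share the
non-clique $Q_j$. The vertices $x$ and $y$ are complete to the non-cliques $P_1$
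and $Q_n$. So the whole chain lies in one $\Gam_i$.

(4) The group $A(\Gam)$ is the graph product over $\Gam\ssm\{a\}$ with $F_2$ at $b$
and $\Z$ elsewhere. The criterion does not distinguish $F_2$ from $\Z$.

(5) For $m\ge10$, define a graph on $x,v_1,\ldots,v_m,y$ as follows. Join $v_i$ to
$v_j$ when $|i-j|\in\{1,3\}$. Join $x$ to $v_1,v_2,v_3$, and $y$ to
$v_{m-2},v_{m-1},v_m$. The squares $\Om_j=\{v_j,\ldots,v_{j+3}\}$ form a chain from
$x$ to $y$.

This graph is weakly chordal. Indeed, consider an induced cycle that is not a
triangle. If it passes through $x$, then it contains $v_1$ and $v_3$, and every
neighbor of $v_1$ is adjacent to $v_3$. So it is a square. The case of $y$ is
symmetric. Otherwise, its vertex $v_i$ of least index has the neighbors $v_{i+1}$
and $v_{i+3}$. The other neighbor of $v_{i+1}$ is $v_{i+2}$ or $v_{i+4}$, so again
the cycle is a square. The complement of a cycle of length at least six has
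diameter two and contains two disjoint triangles. This cannot occur, since every
triangle contains $x$ or $y$, and these are at distance greater than two.

In any chain, each of the two end vertices lies on an edge shared by two triangles.
The only such edges are $\{x,v_2\}$ and $\{v_{m-1},y\}$. The end vertices are
non-adjacent, so the chain meets both edges. A chain is connected, so its number of
vertices tends to infinity with $m$. Hence the minimal induced subgraphs of these
graphs whose Artin groups lie in $\mS$ have unbounded size.
\end{proof}

The proof of (1) shows that both decision problems lie in NP. We leave their exact
complexity open.

\begin{prob}
Can the existence of a chain in a weakly chordal graph be decided in polynomial time?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AM2015}
Y.~Antol\'{\i}n and A.~Minasyan, \emph{Tits alternatives for graph products},
J. Reine Angew. Math. \textbf{704} (2015), 55--83.

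\bibitem{BBH2000}
A.~Berry, J.-P. Bordat and P.~Heggernes, \emph{Recognizing weakly triangulated
graphs by edge separability}, Nordic J. Comput. \textbf{7} (2000), 164--177.

\bibitem{BT2001}
V.~Bouchitt\'e and I.~Todinca, \emph{Treewidth and minimum fill-in: grouping the
minimal separators}, SIAM J. Comput. \textbf{31} (2001), 212--232.

\bibitem{CS2011}
P.-E. Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes},
Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem{css2008}
J.~Crisp, M.~Sageev and M.~Sapir, \emph{Surface subgroups of right-angled Artin
groups}, Internat. J. Algebra Comput. \textbf{18} (2008), 443--491;
arXiv:0707.1144.

\bibitem{genevois2017}
A.~Genevois, \emph{Cubical-like geometry of quasi-median graphs and applications to
geometric group theory}, Ph.D. thesis, Aix-Marseille Universit\'e, 2017.

\bibitem{green1990}
E.~R. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

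\bibitem{hayward1985}
R.~B. Hayward, \emph{Weakly triangulated graphs}, J. Combin. Theory Ser. B
\textbf{39} (1985), 200--208.

\bibitem{HWY2026}
X.~Huang, X.~Wu and S.~Ye, \emph{Virtual inheritance properties of graph products},
arXiv:2606.14148.

\bibitem{kim2008}
S.-h. Kim, \emph{Co-contractions of graphs and right-angled Artin groups},
Algebr. Geom. Topol. \textbf{8} (2008), 849--868.

\bibitem{kim2010}
S.-h. Kim, \emph{On right-angled Artin groups without surface subgroups},
Groups Geom. Dyn. \textbf{4} (2010), 275--307.

\bibitem{kim2012}
S.-h. Kim, \emph{Surface subgroups of graph products of groups}, arXiv:1205.3090.

\bibitem{koberda2026}
T.~Koberda, \emph{Right-angled Artin groups of large girth and finite volume
hyperbolic $3$--manifold groups}, arXiv:2607.01652.

\bibitem{sapir2007}
M.~Sapir, \emph{Some group theory problems}, arXiv:0704.2899.

\bibitem{SDS1989}
H.~Servatius, C.~Droms and B.~Servatius, \emph{Surface subgroups of graph groups},
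Proc. Amer. Math. Soc. \textbf{106} (1989), 573--578.

\bibitem{ST1993}
P.~D. Seymour and R.~Thomas, \emph{Graph searching and a min-max theorem for
tree-width}, J. Combin. Theory Ser. B \textbf{58} (1993), 22--33.

\end{thebibliography}
\end{document}
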